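\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1}}

\begin{document}

\title[Coalescence and curvature without solvability]{Coalescence and the Curvature of the Limit Shape in Non-Solvable Brownian Last-Passage Percolation}
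\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Brownian last-passage percolation in which the drifts and variances of the rows are arbitrary periodic sequences. When both vary, the model has no known exact solution and no symmetry that determines its shape. We prove that the shape function is twice continuously differentiable, with strictly negative second derivative in every direction, and that height increments converge to Brownian motion. It follows that passage times fluctuate on the exact order $n^{1/3}$ and geodesics on the exact order $n^{2/3}$. The proof starts from the covariance--coalescence identity, which here carries a random weight, the variance of the row on which two geodesics merge. On a cylinder the identity becomes a uniformly parabolic equation for the free energy, and this yields estimates on every scale. A regeneration argument at the coalescence point then shows that the weight decouples from the heights faster than any power of the logarithm of the distance.
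\end{abstract}

\maketitle

\section{Introduction}

In a planar last-passage model, the optimal weight of an $n$-step path in direction $v$ grows like $ng(v)$ for a concave shape function $g$. Kardar--Parisi--Zhang (KPZ) theory makes three linked predictions when the disorder has short range. The shape function has a continuous, nonzero curvature. The optimal weight, as a function of the starting point, is Brownian on large scales. The weight fluctuates on the scale $n^{1/3}$ and the optimal path on the scale $n^{2/3}$. All three hold in standard Brownian last-passage percolation (BLPP), which is exactly solvable \cite{Bar01,GTW01,OY01} and converges to the directed landscape \cite{DOV22}. For models with neither an exact solution nor a continuous symmetry relating the directions, curvature has usually been a hypothesis \cite{New95,NP95}.

Rassoul-Agha, Shen, Zhang and Zheng \cite{RSZZ26} expressed the spatial derivative of the BLPP height covariance through a coalescence probability. Zhang \cite{Zha26} and Gu, Quastel and Xian \cite{GQX26} carried this identity to the directed landscape. At finitely many layers it comes from Gaussian integration by parts and an exchange of path tails, and neither step needs solvability. Starting from it, we prove all three predictions for a family of models outside the solvable class.

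Fix $p$-periodic sequences $\sigma_i>0$ and $\mu_i\in\R$, $i\in\Z$. Put $\sigma_-=\min\sigma_i$, $\sigma_+=\max\sigma_i$ and $\mu_*=\max\mu_i$. Row $i$ carries the process $X_i(x)=\sigma_iB_i(x)+\mu_ix$, where the $B_i$ are independent two-sided standard Brownian motions. A path from $(x,s)$ to $(y,t)$ is a sequence $x=\gamma(s)\le\dots\le\gamma(t)=y$. It occupies $I_i=[\gamma(i),\gamma(i+1)]$ on row $i$, and two paths meet on that row if their intervals intersect. Set
\[
 L(x,s;y,t)=\max_\gamma\sum_{i=s}^{t-1}\bigl[X_i(\gamma(i+1))-X_i(\gamma(i))\bigr],\qquad
 g(v)=\lim_{n\to\infty}\frac{\E L(0,0;nv,n)}n .
\]
With equal variances the model is solvable. With equal drifts, Brownian scaling gives $g(v)=c\sqrt v+\mu_*v$. In general neither applies. The rows form a line of Brownian queues in tandem, whose stationary law fails to have product form when the variances differ \cite{HW87}.

For a slope $\rho>\mu_*$, a boundary strength $\alpha\in[0,\sigma_+]$ and a terminal line $n$, define the height
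\begin{equation}\label{eq:height}
 H(x,t)=\max_{y\ge x}\{L(x,t;y,n)-\rho(y-x)+\alpha B(y)\},\qquad H(x)=H(x,0),
\end{equation}
where $B$ is another independent Brownian motion. Let $\pi_x$ be the maximizing path of $H(x)$ and let $\tau(a,x)$ be the first row on which $\pi_a$ and $\pi_x$ meet. Put $w(a,x)=\sigma_{\tau(a,x)}^2$, and $w(a,x)=\alpha^2$ if they do not meet. The covariance--coalescence identity now reads
\begin{equation}\label{eq:variogram}
 \Var(H(R)-H(0))=\int_0^R\E\, w(0,x)\,dx .
\end{equation}
The weight $w$ is random and is correlated with the heights. Most of our work goes into showing that this correlation disappears at a summable rate over the dyadic scales.

\begin{theorem}[Curvature and Brownian increments]\label{thm:main}
For every choice of the periodic sequences $(\sigma_i)$ and $(\mu_i)$ the following hold.
\begin{enumerate}
\item[(i)] The shape function is twice continuously differentiable on $(0,\infty)$, and $g''(v)<0$ for every $v>0$.
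\item[(ii)] There is a continuous function $\bar\sigma:(\mu_*,\infty)\to[\sigma_-,\sigma_+]$ such that, as $R\to\infty$ with $n\ge R^5$, the process $x\mapsto R^{-1/2}(H(Rx)-H(0))$ converges in law, locally uniformly, to a two-sided Brownian motion of variance rate $\bar\sigma(\rho)^2$. For every $q<\infty$,
\begin{equation}\label{eq:rate}
 \bigl|R^{-1}\Var(H(R)-H(0))-\bar\sigma(\rho)^2\bigr|\le C_q(\log R)^{-q}.
\end{equation}
\end{enumerate}
\end{theorem}

\begin{corollary}[KPZ exponents in every direction]\label{cor:exponents}
For each $v>0$ there are $0<c<C<\infty$ such that $L_n=L(0,0;nv,n)$ satisfies, for all large $n$,
\[
 cn^{2/3}\le\Var L_n\le Cn^{2/3},\qquad cn^{1/3}\le ng(v)-\E L_n\le Cn^{1/3}.
\]
If $\gamma$ is the geodesic of $L_n$, then $n^{-2/3}\max_t|\gamma(t)-tv|$ is tight in $(0,\infty)$ as $n\to\infty$.
\end{corollary}

Section~\ref{sec:applications} derives the corollary and compares the results with earlier work. Section~\ref{sec:finite} proves the weighted identity. Its version on a cylinder shows that the curvature measure is doubling. Section~\ref{sec:scale} turns this into estimates on each scale, before the exponents are known. Section~\ref{sec:regen} shows that a box around the coalescence point can erase the influence of everything outside it. Section~\ref{sec:many} repeats this on many scales and proves Theorem~\ref{thm:main}.

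\section{Discussion and applications}\label{sec:applications}

\subsection{Fluctuation and wandering exponents}
Section~\ref{sec:scale} associates to a spatial scale $W$ the weight scale $\sqrt W$ and a time scale $N(W)$ defined by the curvature. Theorem~\ref{thm:main}(i) says that $N(W)$ is of order $W^{3/2}$.

\begin{proof}[Proof of Corollary~\ref{cor:exponents}]
Take $\rho=g'(v)$ and a dyadic $W$ with $N(W/2)<n\le N(W)$. Then $W$ is of order $n^{2/3}$ and $t=n/N(W)$ is bounded below. In the notation of Section~\ref{sec:scale}, $L_n-ng(v)=\sqrt W\,G$ with $G=\cL(0,0;0,t)$. Lemma~\ref{lem:tools}(a) gives all the upper bounds, and Lemma~\ref{lem:tools}(c) gives $\E G\le-c$.

Choose $M$ with $\P(G\ge-M)\ge1/2$. By \eqref{eq:cone}, with probability at least $1/2$ all competing paths that leave a large rectangle have weight below $-M-1$. Lemma~\ref{lem:tools}(d) and the Harris inequality then give $\P(G\le-M-1)\ge c$. Thus $\Var G\ge c$.

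Finally fix $l$ and put $\ell=2^{-l}W$. A path that stays within $\eta_0\ell$ of the straight line has scaled weight at most $2^{-l/2}\sum\zeta_i+O(1)$. Here the sum contains at least $c2^l$ independent copies of the variable $\zeta$ of Lemma~\ref{lem:tools}(c) on scale $\ell$. This bound tends to $-\infty$ in probability as $l\to\infty$, uniformly in large $n$, while $G$ is tight.
\end{proof}

\subsection{Connections to earlier results and open problems}

\subsubsection*{Regularity of shape functions}
Bakhtin and Dow proved differentiability in continuous-space models by shearing the environment \cite{BD26}. A preprint of OpenAI \cite{OAI26} proves strict convexity and differentiability for exponential first-passage percolation on $\Z^2$. Janjigian, Rassoul-Agha and Sepp\"al\"ainen \cite{JRS26} prove differentiability for the corner growth model with general weights. Spece \cite{Spe26} reports that an unrefereed draft, \emph{Fluctuations and curvature in planar first-passage percolation}, claims uniform curvature for lattice first-passage percolation. We have not seen that draft and do not use it. Uniform curvature is a quadratic bound on the shape. For our different model, Theorem~\ref{thm:main} gives existence and continuity of the second derivative and identifies the scaling limit of the height increments. For fluctuations in general lattice models, the classical results are the variance bound $n/\log n$ of \cite{BKS03} and the conditional scaling relation of \cite{Cha13}.

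\subsubsection*{Sources of the method}
Lemma~\ref{lem:identity} adapts the computation of \cite{RSZZ26}, in the form with test functions given in \cite{GQX26}. Gu and Quastel \cite{GQ24} used such an identity as a Stein equation to prove invariance of white noise for the stochastic Burgers equation, where the weight is constant. Equation \eqref{eq:pde} is a differential form of the finite-size correction predicted by Krug and Meakin \cite{KM90}. Bounding an exit point by comparing nearby slopes is in the spirit of \cite{BCS06}. Coupling through nested boxes goes back to the incipient infinite cluster \cite{Kes86,GPS13}. Modifications that steer geodesics appear in \cite{BK93,BSS14}, and the combination of good scales with a bound on a ratio of conditional probabilities is modeled on \cite{GM21}.

\subsubsection*{What remains open}
We do not prove a Tracy--Widom limit or convergence to the directed landscape. Theorem~\ref{thm:main} supplies the two constants, $g''(v)$ and $\bar\sigma$, by which such a limit should be normalized. The true rate in \eqref{eq:rate} should be polynomial, which would make $g''$ H\"older continuous. We also do not treat lattice models. The proof uses continuous translations and the bound $w\ge\sigma_-^2$ for geodesics that meet.

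\section{The finite-layer identity and the cylinder}\label{sec:finite}

\subsection{The dual shape function}
Let $Z_n(\rho)$ be $H(0)$ for $\alpha=0$, and let $Y_n(\rho)$ be the endpoint of its geodesic. We call geodesics with $\alpha=0$ \emph{flat}. The means $\E Z_n$ are superadditive along multiples of $p$, and by Gaussian concentration
\[
 j(\rho):=\lim_n n^{-1}\E Z_n(\rho)=\sup_{v>0}\{g(v)-\rho v\}.
\]
Comparison with standard BLPP gives $g(v)\le2\sigma_+\sqrt v+\mu_*v$. Together with paths that move only on rows of drift $\mu_*$, this shows
\begin{equation}\label{eq:jbounds}
 \frac{\sigma_-^2}{2p(\rho-\mu_*)}\le j(\rho)\le\frac{\sigma_+^2}{\rho-\mu_*}.
\end{equation}
As a function of the vector $(\rho-\mu_i)_{0\le i<p}$, $j$ is positive, convex and, by Brownian scaling, homogeneous of degree $-1$. Hence $1/j$ is concave and $j''\ge2(j')^2/j$. The \emph{curvature measure} $\m=j''$ therefore satisfies
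\begin{equation}\label{eq:lowercurv}
 \m(I)\ge c|I|.
\end{equation}
Here and below, constants are uniform for slopes in a compact subset of $(\mu_*,\infty)$, which we enlarge when necessary. They do not depend on $n$ or $\alpha$. Shifting or reversing the periodic sequence does not change $j$. Our estimates therefore hold from any starting row, and also for paths run backward from a fixed endpoint.

Distinct paths have weights whose difference is a nondegenerate Gaussian variable. So each fixed optimization problem almost surely has a unique maximizer. Such a geodesic cannot cross another geodesic and cross back, and $\pi_a,\pi_x$ agree after they meet. Exchanging tails also shows that $L(x,s;y,t)-L(a,s;y,t)$ is nondecreasing in $y$ when $a<x$.

The \emph{noise} in a region is the restriction to it of the white noises $dB_i$. We use three standard Gaussian inequalities. Events that are decreasing in the noise are positively correlated (the Harris inequality, see \cite{Pit82}). Next, let $G$ be a maximum of path weights plus constants, and let $T$ be an intersection of upper bounds on path weights. Then $y\mapsto\P(G\le y,\,T)$ is log-concave \cite{Pre73}. Finally, $\P(G\le y)$ is the standard normal distribution function of a concave function of $y$ \cite{Ehr83}.

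\subsection{The weighted identity}

\begin{lemma}[Covariance and coalescence]\label{lem:identity}
Let $\Phi\in C^1(\R^d)$ have a gradient of polynomial growth. Suppose that $\alpha=0$ or $\sum_i\partial_i\Phi=0$. With $\Phi$ evaluated at $(H(a_1),\dots,H(a_d))$,
\begin{equation}\label{eq:identity}
 \E\bigl[\Phi\cdot(H(b')-H(b))\bigr]=\frac12\sum_i\int_b^{b'}\sgn(a_i-x)\,\E\bigl[\partial_i\Phi\cdot w(a_i,x)\bigr]\,dx .
\end{equation}
For $G_x=L(x,0;x+y,n)$ with $y>0$,
\begin{equation}\label{eq:p2p}
 \Var(G_R-G_0)\le2\sigma_+^2\int_0^R\P(\text{the geodesics of $G_0$ and $G_x$ meet})\,dx .
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step 1. Positive temperature.}
Replace each maximum by $\beta^{-1}\log\int e^{\beta\,\mathrm{weight}}\,d\gamma$. Write $\langle\cdot\rangle$ for the Gibbs average over paths sampled independently given the noise. If the covariance $\Sigma$ of a Gaussian vector is Lipschitz in a parameter, the derivative of $\E\Psi$ is $\frac12\sum\dot\Sigma_{kl}\E\partial_{kl}\Psi$. This formula extends to functions of free energies on approximating the path integrals by finite sums.

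Parametrize a path $\gamma'$ from $x$ by its displacements from $x$, and subtract $\alpha B(x)$ from its weight. The law of this field does not depend on $x$. Only its covariance with a path $\gamma$ from $a_i$ does. Put $s_k=\sgn(\gamma(k)-\gamma'(k))$. The rows contribute $\sum_k\sigma_k^2|I_k\cap I_k'|$ to that covariance, with $x$-derivative
\[
 \Omega(\gamma,\gamma')=\frac12\sum_k\sigma_k^2(s_k+s_{k+1})\ind\{I_k\cap I'_k\ne\varnothing\}.
\]
Restore $\alpha B(x)$ by Gaussian integration by parts. The boundary then contributes $\frac12\alpha^2(s_n+\sgn\gamma'(n))$. The second summand does not depend on $i$, so it cancels under our hypothesis on $\Phi$.

Now exchange the two paths after their first meeting row $\tau$. This preserves the Gibbs measure and the set of meeting rows, and it reverses $s_k$ for $k>\tau$. Before the meeting the sign equals $s_0$. Hence
\begin{equation}\label{eq:swap}
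 \langle\Omega\rangle=\tfrac12s_0\langle\sigma_\tau^2\ind_{\rm meet}\rangle,\qquad
 \langle s_n\rangle=s_0\langle1-\ind_{\rm meet}\rangle .
\end{equation}
This is \eqref{eq:identity} at inverse temperature $\beta$. With fixed endpoints, exchange the portions between the first and last meeting rows. Two terms of $\Omega$ survive, so $|\langle\Omega\rangle|\le\sigma_+^2\langle\ind_{\rm meet}\rangle$.

\step{Step 2. Zero temperature.}
As $\beta\to\infty$ the free energies converge in every $L^q$, and the Gibbs measures concentrate on the geodesics. Meeting is a closed condition, which gives \eqref{eq:p2p}. For \eqref{eq:identity} it suffices that the first intersection of $\pi_a$ and $\pi_x$, $a<x$, almost surely has positive length.

We argue as in \cite{GQX26}. Suppose the intersection is a single point $u$. Let $m>\tau$ be the last index with $\pi_a(m)=u$, and set $X_n(y)=\rho y-\alpha B(y)$ for this argument. Optimality of $\pi_a$ makes $u$ a local maximum of $X_\tau-X_m$, so almost surely $u\ne x$. Optimality of $\pi_x$ then makes $u$ a local maximum of $X_k-X_m$ for some $k<\tau$. These two processes form a nondegenerate planar Brownian motion with drift. A common local maximum confines it, on each side of $u$, to a wedge of angle less than $\pi$. The wedge exit exponent exceeds $1/2$ \cite{Spi58}. So an interval of length $\eps$ contains a common local maximum of fixed range with probability $o(\eps)$, and almost surely there is none.
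\end{proof}

Taking $\Phi=(z_2-z_1)^{q-1}$ with $q$ even gives \eqref{eq:variogram} and
\begin{equation}\label{eq:increments}
 \|H(x)-H(a)\|_q\le C_q|x-a|^{1/2}.
\end{equation}
Next let $a_1<\dots<a_d$, and let $\Phi$ have bounded second derivatives with $\sum_i\partial_i\Phi$ constant. Write $\hat H=(H(a_i)-H(0))_i$, and let $\hat B$ be an independent Brownian motion at the same points. Differentiate along $U_t=\sqrt t\,\hat H+\sqrt{1-t}\,\sigma\hat B$ and apply \eqref{eq:identity} to each $\partial_k\Phi$. The Hessian has zero row sums, so
\begin{equation}\label{eq:stein}
 \E\Phi(\hat H)-\E\Phi(\sigma\hat B)
 =-\frac14\sum_{i<k}\int_0^1\!\!\int_{a_i}^{a_k}\E\bigl[\partial_{ik}\Phi(U_t)\bigl(w(a_i,x)+w(x,a_k)-2\sigma^2\bigr)\bigr]\,dx\,dt .
\end{equation}
Indicate the terminal line by a subscript. For $m\in p\Z$, metric composition gives
\begin{equation}\label{eq:compose}
 \E H_{n+m}(0)-\E H_n(0)=\E\max_y\{L(0,0;y,m)-\rho y+H_n'(y)-H_n'(0)\},
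\end{equation}
where $H_n'$ is an independent copy of $H_n$. The Ces\`aro limit of the left side is $mj(\rho)$, since $B(y)$ grows sublinearly. Take $\alpha=\sigma_+$, so that $\sigma_-^2\le w\le\sigma_+^2$. Apply \eqref{eq:stein} to soft maxima, whose mixed derivatives are nonpositive. We obtain
\begin{equation}\label{eq:sandwich}
 \E\max_y\{L(0,0;y,m)-\rho y+\sigma_-B(y)\}\le mj(\rho)\le\E\max_y\{L(0,0;y,m)-\rho y+\sigma_+B(y)\}.
\end{equation}
For other $m$ this holds with a bounded error.

\subsection{The cylinder}
Write $I_\delta=[\rho-\delta,\rho+\delta]$.

\begin{proposition}[Doubling of the curvature measure]\label{prop:doubling}
For small $\delta$, $\m(I_{2\delta})\le C\m(I_\delta)$.
\end{proposition}

\begin{proof}
\textbf{Step 1. A parabolic equation.}
Fix $\beta\ge1$ and let $R\ge1$. Replace $X_i(x)$ by $\sigma_ib_i(x)+(\mu_i+\sigma_i\chi(\xi_i))x$. Here the $b_i$ are $R$-periodic Brownian bridges and the $\xi_i$ are $N(0,1/R)$, all independent. The smooth function $\chi$ is the identity near $0$, has bounded derivatives, and satisfies $\chi'(\xi)\ge c/(1+\xi^2)$. Its range is so small that every drift stays below $\rho-c$. Let $u_n(R,\rho)$ be $n^{-1}$ times the mean free energy from $0$ with $\alpha=0$, for $n\in p\Z$.

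Shortening $I_i$ by $R$ changes the weight only through the drift. Thus $\lfloor|I_i|/R\rfloor$ is geometric under the Gibbs measure, with ratio at most $e^{-c\beta R}$. In particular $\langle|I_i|\rangle\le CR$.

The bridge increments over $I$ and $I'$ have covariance $\sum_{k\in\Z}|I\cap(I'+kR)|-|I||I'|/R$. We differentiate $u_n$ in $R$ by the formula used in Lemma~\ref{lem:identity}. The term $-|I||I'|/R$ and the variance of $\xi_i$ together contribute, on row $i$,
\[
 \frac1{2nR^2}\,\E\bigl[\beta\sigma_i^2(1-\chi'(\xi_i)^2)\Var_{\rm Gibbs}|I_i|-\sigma_i\chi''(\xi_i)\langle|I_i|\rangle\bigr].
\]
The integrand vanishes for $\xi_i$ near $0$. Also $\beta\sigma_i\chi'\Var_{\rm Gibbs}|I_i|=\partial_{\xi_i}\langle|I_i|\rangle$ has integral at most $CR$. So these terms total $O(e^{-cR})$. The same bound holds for overlaps of a path with its own translates, which require $|I_i|>R$.

It remains to count overlaps of $\gamma$ with translates of an independent sample $\gamma'$. The path $\gamma'+kR$ is a Gibbs sample from $kR$, so \eqref{eq:swap} gives
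\begin{equation}\label{eq:winding}
 \partial_Ru_n=\frac\beta{2n}\sum_{k\ge1}k\,\E\bigl\langle\sigma_\tau^2\ind\{\gamma\text{ meets }\gamma'+kR\}\bigr\rangle+O(e^{-cR}).
\end{equation}
Put $D=\gamma(n)-\gamma'(n)$. By \eqref{eq:swap} the meeting probability is $2\langle\ind\{D>kR\}\rangle$. We have $\sum_k2k\ind\{D>kR\}=D_+^2/R^2+O(D_+/R)$, and $\partial_\rho^2u_n=\beta n^{-1}\E\langle D_+^2\rangle$ has locally bounded integral in $\rho$. In the variable $s=1/R$ we conclude that
\begin{equation}\label{eq:pde}
 -\partial_su_n=a\,\partial_\rho^2u_n+e_n,\qquad \tfrac12\sigma_-^2\le a\le\tfrac12\sigma_+^2,\qquad \int|e_n|\,d\rho\le Ce^{-c/s}+o(1),
\end{equation}
where $o(1)\to0$ as $n\to\infty$, locally uniformly in $s>0$.

By Jensen's inequality $nu_n$ is superadditive, so $u=\lim u_n=\sup u_n$ exists. Let $j_\beta$ be the corresponding limit in the plane. At fixed $n$, $u_n$ tends to its planar value as $R\to\infty$, and by \eqref{eq:winding} it exceeds that value by at most $Ce^{-cR}$. Hence $u\to j_\beta$ as $s\to0$. Superadditivity and the bound $j_\beta(\rho)\le j(\rho-\eps)-\beta^{-1}\log(\beta\eps)$ give $j_\beta\to j$ as $\beta\to\infty$. Put $m_s=\partial_\rho^2u$ for $s>0$ and $m_0=j_\beta''$, restricted to a fixed compact interval. Their masses are bounded uniformly in $s$ and $\beta$, because $u$ is convex and locally bounded.

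\step{Step 2. Two test functions.}
Let $x$ denote the signed distance from $\rho$. Fix $A\ge1$ and $0\le s'\le\delta^2/4$, and put $t=s-s'+\delta^2/(16A^2)$. The function $\varphi=(\delta^2/t)^{q}(1-z)_+^2$, with $z=x^2/(4A^2t)$, satisfies $a\varphi_{xx}\ge\varphi_s$ when $q$ is large. Indeed, on $\{z<1\}$ the difference is a positive multiple of
\[
 q(1-z)^2-(2z+a/A^2)(1-z)+2az/A^2 .
\]
We test \eqref{eq:pde} against $\varphi_{xx}$ over $s'\le s\le\delta^2$ and let $n\to\infty$. This gives
\begin{equation}\label{eq:B1}
 m_{\delta^2}(I_{A\delta})\le C_A\bigl(m_{s'}(I_{\delta/2})+\delta\bigr).
\end{equation}
The case $s'=0$ is a limit, and for $\delta$ bounded below the inequality is trivial. The function $e^{\sigma_+^2s/\delta^2}/\cosh(x/\delta)$ satisfies the opposite differential inequality. After multiplication by a fixed cutoff it gives, for $0\le s'\le\delta^2$,
\begin{equation}\label{eq:B2}
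 m_{s'}(I_\delta)\le CS(\delta),\qquad S(\delta)=\delta+\int e^{-|x|/\delta}\,m_{\delta^2}(dx).
\end{equation}

\step{Step 3. Comparison of scales.}
Put $V(\delta)=m_{\delta^2}(I_\delta)+\delta$, and set $m_s=m_1$ for $s>1$. By \eqref{eq:B1}, $V(\delta)\le C_0V(\delta/2)$. Splitting the integral in $S$ into dyadic annuli, we find that $T(\delta)=S(\delta)/V(\delta/2)$ satisfies
\[
 T(\delta)\le C_A+C\sum_{2^i>A}e^{-2^{i-1}}C_0^{\,i}\,T(2^i\delta).
\]
Choose $A$ so that the coefficients sum to at most $1/2$. Since $T$ is bounded for $\delta$ bounded below, induction bounds it for all $\delta$. Therefore $m_0(I_\delta)\le CV(\delta/2)\le C(m_0(I_{\delta/4})+\delta)$, uniformly in $\beta$. Let $\beta\to\infty$ and absorb $\delta$ by \eqref{eq:lowercurv}.
\end{proof}

A doubling measure on the line gives comparable masses to adjacent intervals of equal length. Iterating, there is $\kappa\in(0,1)$ such that
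\begin{equation}\label{eq:power}
 c(|I|/|I'|)^{1/\kappa}\le\m(I)/\m(I')\le C(|I|/|I'|)^{\kappa}\qquad\text{for intervals }I\subset I'.
\end{equation}
In particular $j$ is continuously differentiable.

\section{Estimates on one scale}\label{sec:scale}

Fix $\rho$ and put $v=-j'(\rho)$. For large $W$ let $\delta=W^{-1/2}$, and let $N=N(W)$ be the smallest number of the form $p2^k$ that is at least $W/\m(I_\delta)$. By \eqref{eq:lowercurv} and \eqref{eq:power}, for $A\ge1$,
\begin{equation}\label{eq:N}
 N(W)\le CW^{3/2},\qquad N(2W)\ge2N(W),\qquad cA^{1+\kappa/2}\le\frac{N(AW)}{N(W)}\le CA^C .
\end{equation}

\begin{lemma}[Point-to-line moments]\label{lem:moments}
For $n\le N(W)$ and $q<\infty$,
\[
 \|Z_n(\rho)-nj(\rho)\|_q\le C_q\sqrt W,\qquad\|Y_n(\rho)-nv\|_q\le C_qW .
\]
\end{lemma}

\begin{proof}
Take $q$ even and put $s(\rho)=\|Z_n(\rho)-nj(\rho)\|_q$. Let $s^*$ be the largest of $s(\rho)$ and $s(\rho\pm\delta)$. From $Z_n(\rho\mp\delta)\ge Z_n(\rho)\pm\delta Y_n$ we get
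\begin{equation}\label{eq:exit}
 \|Y_n-nv\|_q\le4s^*/\delta+n\m(I_\delta).
\end{equation}
Apply \eqref{eq:identity} with $\alpha=0$, $\Phi=(H(0)-\E Z_n)^{q-1}$ and $b=0$. Let $b'\to\infty$, using that the noise is mixing under translation. With $\ell=\int_0^\infty\ind\{\pi_0\text{ meets }\pi_x\}\,dx$ this gives
\[
 \E(Z_n-\E Z_n)^q\le C\,\E[(Z_n-\E Z_n)^{q-2}\ell].
\]
Geodesics that meet share their endpoint, so $\P(\ell>x)\le2\P(|Y_n-nv|\ge x/2)$. Hence $\|Z_n-\E Z_n\|_q^2\le C\|Y_n-nv\|_q$.

For the mean, $\sigma_+(B(y)-B(nv))\le\eps\delta|y-nv|+\xi$ with $\E\xi\le C/(\eps\delta)$. By \eqref{eq:sandwich} and convexity of the maximum,
\[
 nj\le(1-\eps)\E Z_n+\eps\bigl(nj+2s^*+n\delta\m(I_\delta)\bigr)+C/(\eps\delta).
\]
Also $\E Z_n\le nj+C$. For small $\eps$ these bounds combine to $s(\rho)\le s^*/4+C(\delta^{-1}+n\delta\m(I_\delta))$.

Use this at the slopes $\rho+i\delta$ for $|i|\le c/\delta$. By \eqref{eq:power}, the numbers $s_i=s(\rho+i\delta)$ satisfy
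\[
 s_i\le\tfrac13\max(s_{i-1},s_{i+1})+C\sqrt W(1+|i|)^C .
\]
Trivially $s_i\le Cn$. Iteration gives $s^*\le C\sqrt W$, and \eqref{eq:exit} completes the proof.
\end{proof}

The \emph{centered weight} of a path from $(x,s)$ to $(y,t)$ is its weight minus $\rho(y-x)+j(\rho)(t-s)$. Its \emph{position} at time $t$ is $\gamma(t)-vt$. \emph{On scale $W$} we divide positions by $W$, times by $N$ and centered weights by $\sqrt W$. Write $\cL$ and $\cH$ for the resulting passage times and heights. We view a path as the connected curve formed by its horizontal segments and vertical steps. Rounding, and cutting a path inside a row, cause errors that are bounded before scaling, and we ignore them. The letter $\Xi$ denotes a random variable with all moments bounded uniformly in $W$. Put $[x]=1+|x|$.

\begin{lemma}[Uniform bounds]\label{lem:uniform}
The following hold on scale $W$.
\begin{enumerate}
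\item[(a)] With $\Xi$ depending only on the rows in $[0,1]$,
\begin{equation}\label{eq:cone}
 \cL(x,s;y,t)\le\Xi[x]^{1/4}-|y-x|\qquad(x,y\in\R,\ 0\le s<t\le1).
\end{equation}
\item[(b)] Up to time $1$, or the terminal line if it comes first, $|\cH(x,t)-\cH(0,0)|\le\Xi[x]^{3/4}$. Up to the same time, all geodesics of $H$ from points of $[0,1]^2$ stay in $[-\Xi,\Xi]$.
\item[(c)] For $1\le|u|\le W^c$ there is a slope whose flat geodesic from the origin, of any fixed duration at most $1$, stays within $\Xi|u|^{1-c}$ of the line $x=ut$. For fixed $u$ its weight has bounded moments.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $W'\le W$ and $m\le N(W')$. By \eqref{eq:increments} and chaining, in the original coordinates,
\[
 |H(y,t+m)-H(x+mv,t+m)|\le\Xi\sqrt{W'}+|y-x-mv|/\sqrt{W'}\qquad\text{for all }y.
\]
Insert this into metric composition and use Lemma~\ref{lem:moments} at the slopes $\rho$ and $\rho\pm W'^{-1/2}$. It follows that $H(x,t)-H(x+mv,t+m)-mj$ has $L^q$ norm at most $C_q\sqrt{W'}$. By \eqref{eq:N}, $\cH$ is therefore H\"older in both variables in every $L^q$. Kolmogorov's criterion and a union bound over unit squares give the first part of (b).

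For $\alpha=0$ and $n=N$ the height is stationary in $x$, so the same argument gives $|\cH(x,t)|\le\Xi[x]^{1/4}$. Apply this at the slopes $\rho\mp2\delta$. By \eqref{eq:power} their scales and centerings differ from ours by bounded amounts. A passage time is at most the difference of the heights at its endpoints, so
\[
 \cL(x,s;y,t)\pm2(y-x)\le\Xi([x]^{1/4}+[y]^{1/4}).
\]
This implies \eqref{eq:cone}. Along a geodesic of $H$ the weight equals the difference of heights. Comparing with \eqref{eq:cone} completes (b).

For (c), choose $\rho'$ with $-j'(\rho')=v+uW/N$. The interval between $\rho$ and $\rho'$ has mass $|u|W/N$, so its length is between $c|u|^\kappa\delta$ and $C|u|^{1/\kappa}\delta$. By \eqref{eq:power}, $\m([\rho'-\delta,\rho'+\delta])\le C|u|^{1-\kappa^2}W/N$. At slope $\rho'$, the spatial scale $C|u|^{1-\kappa^2}W$ thus has time scale at least $N$. Apply (b) and Lemma~\ref{lem:moments} there.
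\end{proof}

We often use the following remark. If a path has weight at least $-M$, and all its subpaths have weight at most $M$, then all its subpaths have weight at least $-3M$.

\begin{lemma}[Typical and atypical configurations]\label{lem:tools}
Fix a bounded rectangle and numbers $\eps,\theta,A,M>0$. On scale $W$, uniformly in large $W$, the following hold.
\begin{enumerate}
\item[(a)] Let $t\in[\theta,1]$. The infimum of $\cL(x,0;y,t)$ over $|x|,|y|\le A$ is tight, and so is the largest absolute position reached by the corresponding geodesics. The variable $\cL(0,0;0,t)$ has bounded moments.
\item[(b)] As $\theta'\to0$, with probability tending to $1$, every path in the rectangle with duration at most $\theta'$ and lateral extent at least $\eps$ has weight at most $-M$.
\item[(c)] For $t\in[\theta,1]$, $\E\max_y\cL(0,0;y,t)\le-c$. There is $\eta_0>0$ such that $\zeta=\sup_{|x|\le\eta_0}\max_y\cL(x,0;y,1)$ has bounded moments and mean at most $-c$.
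\item[(d)] With probability at least $c$, every path in the rectangle of diameter at least $\eps$ has weight at most $-M$.
\item[(e)] With probability at least $c$, the $\eps$-neighborhood of a given segment from time $0$ to time $1$ contains a path of weight at least $M$ joining the ends of the segment.
\item[(f)] There is $\eta\in(0,1)$ such that the geodesics from $(0,0)$ to $(0,1)$ and from $(\eta,0)$ to $(\eta,1)$ meet with probability at least $c$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Consider the flat geodesics of duration $t$ that start in $[-A,A]$, and the backward flat geodesics that end there. For large $A'$, with high probability they stay in $[-A',A']$ and have weight at least $-A'$. Join two geodesics from Lemma~\ref{lem:uniform}(c), with parameters $u$ and $-u$ for a large fixed $u$. With high probability this gives a path of bounded weight that starts left of $-A'$, is right of $A'$ at time $t/2$, and ends left of $-A'$. It meets each forward geodesic before time $t/2$ and each backward one afterward. Splicing the three gives the lower bound, and \eqref{eq:cone} then confines the geodesics. Log-concavity of the distribution function upgrades tightness of $\cL(0,0;0,t)$ to an exponential lower tail.

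(b) Use \eqref{eq:cone} on scale $\lambda W$, with $\lambda$ small, and a union bound over $\lambda^{-C}$ overlapping strips. With probability tending to $1$, a displacement $\eps$ within one such strip has weight at most $\sqrt\lambda(\lambda^{-1/2}-\eps/\lambda)$. The remaining two pieces of the path have tight upper bounds.

(c) Let $y_0$ be the maximizer. By Lemma~\ref{lem:uniform}(c), with probability at least $1/2$ some $y_1\ge y_0+1$ comes within $C$ of the maximum. Adding an independent Brownian motion therefore raises the expected maximum by at least $c$. By \eqref{eq:sandwich} the raised expectation is at most $o(1)$. The statement about $\zeta$ follows from \eqref{eq:increments}.

(d) By (b) we need only treat paths of duration at least some $\theta'>0$. Cut time into strips of scale $\lambda W$. By (c) and the Harris inequality, with probability at least $c(\lambda)$ every crossing of a strip from a point of the rectangle has weight at most $-c\sqrt\lambda$. By \eqref{eq:N} our paths contain at least $c\theta'/\lambda$ crossings. Choose $\lambda$ small, and intersect with the decreasing events supplied by (b) and \eqref{eq:cone}.

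(e) Let $G$ be the best weight of such a path. Cut the segment into pieces of scale $\lambda W$. By \eqref{eq:N}, for small $\lambda$ each piece has displacement at most $1$ on that scale. By (a) and independence of the strips, $\P(G\ge-M')\ge c$ for some $M'$. By (d), $\P(G\le-M'-2)\ge c$. Ehrhard's inequality now gives $\P(G\ge M)\ge c$.

(f) Put $G_x=\cL(x,0;x,1)$. By (c) and (e), the events $G_0\le0$ and $G_0\ge1$ both have probability bounded below. For large $A'$, with high probability $G_0$ and $G_{A'}$ equal their restrictions to disjoint vertical strips. Thus $\Var(G_{A'}-G_0)\ge c$. The meeting probability is nonincreasing in the separation, so \eqref{eq:p2p} proves the claim.
\end{proof}

\section{Regeneration at the coalescence point}\label{sec:regen}

Fix $a<x$ and write $z$ for the first common point of $\pi_a$ and $\pi_x$, and $w=w(a,x)$. Given the noise outside a box, the event that $z$ lies inside may be very unlikely, because it can require a near tie between two routes. We construct a regeneration event that pays for the same tie and otherwise has bounded cost.

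\subsection{Rooms, cells and boxes}
On scale $W$, a \emph{room} is a translate of $[-\Lambda,\Lambda]\times[0,1]$. Its \emph{doors} are the intervals $[0,\eta]$ on its lower and upper sides. Call a room \emph{regular} if the following hold for paths restricted to it.
\begin{enumerate}
\item[(R1)] The geodesics from $(0,0)$ to $(0,1)$ and from $(\eta,0)$ to $(\eta,1)$ meet and stay in $[-\Lambda_1,\Lambda_1]$.
\item[(R2)] Every geodesic between the doors has weight at least $-M_0$ and moves by less than $\eta/10$ in any time $2\theta$.
\item[(R3)] There are two \emph{side paths}, from $(\pm4\Lambda_1,\theta)$ to $(\pm4\Lambda_1,1-\theta)$, each within $\Lambda_1$ of its vertical line. There are paths from every point of the lower door to every point of $[-4\Lambda_1,4\Lambda_1]\times\{\theta\}$, and likewise from time $1-\theta$ to the upper door. All have weight at least $-M_0$.
\end{enumerate}
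Call it \emph{sealed} if every path between its doors that leaves it has weight less than $-M_0$. By Lemma~\ref{lem:tools}(a), (b) and (f) we can choose $\Lambda_1$, $\theta$ and $M_0$ so that, for all large $\Lambda$, a room is regular with probability at least some $c_0>0$. By \eqref{eq:cone} we then fix $\Lambda$ so that it is sealed with probability at least $1-c_0^2/4$. In a regular room, every geodesic between the doors passes through the first common point of the two geodesics in (R1). We call this point the \emph{pinch}.

For $W=2^k$, tile the plane by rooms along the grid $2\Lambda\Z\times\Z$. These are the \emph{cells of level $k$}. The tilings are nested, and cell boundaries lie on rows divisible by $p$. Given a cell $\mathsf c$, use coordinates in which it is $[-\Lambda,\Lambda]\times[0,1]$. Fix $A_0$ and $A\ge A_0+4\Lambda$. The \emph{box} and the \emph{core} of $\mathsf c$ are
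\[
 \mathsf B=[-A-1,A+1]\times[-5,4],\qquad\mathsf C=[-A,A]\times[-5,4].
\]
Boxes of nested cells are nested. Let $\cF(\mathsf c)$ be generated by $B$ and the noise outside $\mathsf B$.

Suppose that the box lies strictly between the starting and terminal lines. Normalize the weights of paths from $a$ by subtracting the passage time from $a$ to $(0,-5)$, and do the same for $x$. Normalize paths to the terminal line, reward included, by subtracting $\cH(0,4)$. Let $f_a,f_x$ be the normalized passage times to the line $-5$, and let $h$ be the normalized height on the line $4$. The function $f_x-f_a$ is nondecreasing. Put
\[
 Q=(f_x-f_a)(A_0)-(f_x-f_a)(-A_0)\ge0 .
\]
Fix $M$, and let $\cE$ be the event that
\begin{itemize}
\item $|f_a|,|f_x|,|h|\le M$ on $[-A-1,A+1]$, and
\item every path that avoids the core, starts at $a$, at $x$ or in $\mathsf B$, and ends in $\mathsf B$ or on the terminal line, has weight at most $M$.
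\end{itemize}
This event does not involve the noise in the core. Given $\cF(\mathsf c)$ it is decreasing.

Finally fix a finite family $\mathcal D$ of rectangles in the core. The cell is \emph{good} if it contains $z$, the event $\cE$ holds, both geodesics lie in $[-A_0,A_0]$ at time $-5$, and some $\mathsf D\in\mathcal D$ has these properties: $\pi_a$ crosses $\mathsf D$ from bottom to top without leaving it, $\pi_x$ avoids it, and $\cL\ge-M$ between all points of its bottom and top.

\begin{proposition}[Regeneration]\label{prop:regen}
Given $A_0,A,M,\mathcal D$, there are $c>0$, $k_0$ and probability laws $\nu_k$, none depending on $a,x,n,\alpha$, with the following property. For every cell $\mathsf c$ of large level $k$, there are a cell $\mathsf c'\subset\mathsf c$ of level $k-k_0$ and an $\cF(\mathsf c')$-measurable $\varpi\in[0,1]$ such that
\begin{equation}\label{eq:regen}
 \E\bigl[\varpi\ind\{z\in\mathsf c',\ w\in\cdot\,\}\mid\cF(\mathsf c)\bigr]=c\,\P(\mathsf c\text{ is good}\mid\cF(\mathsf c))\,\nu_k(\cdot).
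\end{equation}
\end{proposition}

\begin{proof}
All probabilities in this proof are conditional on $\cF(\mathsf c)$. We may assume the first condition of $\cE$.

\step{Step 1. A good cell requires a near tie.}
Fix $\mathsf D\in\mathcal D$ and condition on the noise outside it. Let $S$ be the best weight from $a$ to the terminal line among paths that cross $\mathsf D$ without leaving it. Let $S'$ be the best among paths that avoid $\mathsf D$. Then $S'$ is fixed. Also $S$ is the maximum of $f+\text{weight}+f'$ over crossings of $\mathsf D$, for fixed functions $f,f'$ on its bottom and top. Put $s_0=\max f+\max f'$.

If $\mathsf D$ witnesses goodness, then $S$ is the optimum from $a$, so $S\ge S'$ and $S\ge s_0-M$. The path from $a$ that joins $\pi_x$ at time $-5$ avoids $\mathsf D$. By optimality of $\pi_x$ it loses at most $Q$. Hence $S\in[S',S'+Q]$. The distribution function of $S$ is log-concave, and it is at least $c$ at $s_0-M-1$ by Lemma~\ref{lem:tools}(d). So its density is at most $C$ on $[s_0-M,\infty)$. Summing over $\mathsf D$,
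\begin{equation}\label{eq:upper}
 \P(\mathsf c\text{ is good})\le CQ\,\P(\cE).
\end{equation}

\step{Step 2. Two channels that merge.}
Cut the box into the slabs $[i,i+1]$, $-5\le i\le3$. A \emph{tube} is the $\eps$-neighborhood, within one slab, of a segment crossing that slab. Let $\mathsf Y$ be the union of the following pieces.
\[
\begin{array}{c|l}
 \text{slab}&\text{pieces}\\ \hline
 -5,\ -3&\text{a left and a right vertical tube}\\
 -4,\ -2&\text{two rooms, centered at }\pm(A_0+2\Lambda)\\
 -1&\text{a left and a right slanted tube}\\
 0&\text{the room }\mathsf c\\
 1,\ 3&\text{one vertical tube}\\
 2&\text{one room, centered at }0
\end{array}
\]
The axes of the tubes meet the adjacent doors at their midpoints, except that the slanted axes end at $\eta/5$ and $4\eta/5$. Let $\mathsf Y^+$ be the $\eps$-neighborhood of $\mathsf Y$, taken within each slab. Choose $\eps$ so small that the enlarged tubes are disjoint and end within $\eta/10$ of their axes. A \emph{detour} is a path of diameter at least $\eps/2$ that lies in one slab and in $\mathsf B\setminus\mathsf Y$. A path from the starting line to the terminal line that meets the core and contains no detour stays in $\mathsf Y^+$ during $[-5,4]$.

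Let $\mathsf B'\subset[-2\Lambda_1,2\Lambda_1]\times(\theta,1-\theta)$ be the box of $\mathsf c'$, to be chosen in Step~3. Take constants $M+M_0\ll M_1\ll M_2\ll M_3\ll M_4\ll M_5$, each large in terms of the previous ones. Let $T_i$ be the part of the following list that concerns slab $i$. Only paths inside $\mathsf B$ are considered.
\begin{enumerate}
\item[(T1)] The rooms in slabs $-4,-2,2$ are regular and sealed. The room $\mathsf c$ satisfies (R3).
\item[(T2)] Each tube, except the left one in slab $-3$, contains a path of nonnegative weight joining the ends of its axis. In slab $3$ its weight is at least $M_3$.
\item[(T3)] Paths in one slab that avoid $\mathsf B'$ have weight at most $M_1$. In slabs $\pm3$ the bound is $M_4$ instead, but it remains $M_1$ inside the enlarged right tube of slab $-3$.
\item[(T4)] Every detour has weight at most $-M_5$.
\end{enumerate}
The $T_i$ are independent and do not involve the noise in $\mathsf B'$. Given the noise in $\mathsf Y$, they are decreasing. Put $T=\bigcap T_i$.

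Each $T_i$ has probability bounded below. This remains true if we also ask that $\mathsf c$ be regular and sealed, that (T3) hold for paths through $\mathsf B'$, and that the left tube of slab $-3$ contain a path of weight at least $M_3$ joining the ends of its axis. Indeed, regularity and the lower bounds concern disjoint regions, and Lemma~\ref{lem:tools}(e) applies to the tubes. Sealing and (T3) fail with smaller probability, by the choice of the constants and \eqref{eq:cone}. Finally (T4) is decreasing and independent of the noise in $\mathsf Y$. We add it by Lemma~\ref{lem:tools}(d) and the Harris inequality.

\step{Step 3. The reference problem.}
On $T$, let $S^L,S^R$ be the best weights in $\mathsf Y^+$ from the two pinches of slab $-2$ to the pinch of slab $2$. Let $z^*$ be the first common point of the two maximizers, and $w^*$ the variance of its row. These depend only on the core noise in slabs $-2,\dots,2$.

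If $\mathsf c$ is regular and sealed, both maximizers pass through its pinch. By (R1) and (R2), $z^*$ then lies in $[-\Lambda_1,\Lambda_1]\times[2\theta,1-2\theta]$. Choose $k_0$ so that every cell of level $k-k_0$ meeting this set has its box in the region required above. There are boundedly many such cells. For one of them, which we take as $\mathsf c'$, the measure
\[
 \tilde\nu_k(\cdot)=\P(T_{-2}\cap\dots\cap T_2,\ z^*\in\mathsf c',\ w^*\in\cdot\,)
\]
has mass at least $c$. Let $\nu_k$ be its normalization. By translation invariance we may use the same relative position of $\mathsf c'$, and the same $\nu_k$, for all cells of level $k$.

\step{Step 4. Confinement for every noise in $\mathsf B'$.}
Let $\Gamma^L,\Gamma^R$ be the best weights in $\mathsf Y^+$ between the pinches of slabs $-4$ and $-2$ in the two channels. We claim that on $\cE\cap T$, whatever the noise in $\mathsf B'$, both geodesics stay in $\mathsf Y^+$ during $[-5,4]$, and
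\begin{equation}\label{eq:range}
 |S^L-S^R|\le CM_1 .
\end{equation}

A path without detours cannot cross $\mathsf B\setminus\mathsf C$ from side to side. During $[-5,4]$ it therefore avoids the core or stays in the box. If it also avoids $\mathsf B'$, and has endpoints as in $\cE$, its weight is at most $CM_4$. Now cut a path that avoids $\mathsf B'$ at the ends of a maximal family of disjoint detours. If there are $m\ge1$ of them, its weight is at most $(m+1)CM_4-mM_5\le-M_5/2$.

Let $\mathsf R\supset\mathsf B'$ be the region between the side paths of $\mathsf c$. By (R3), (T2) and $\cE$, each point on its bottom or sides can be reached from $a$ and from $x$, through the right channel, with weight at least $-CM_1$. Each point on its top or sides can be joined to the terminal line with weight at least $M_3-CM_1$. Subpaths of the side paths have weight at least $-CM_1$. In particular the optimum exceeds $M$, so each geodesic meets the core.

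If a geodesic avoids $\mathsf R$, it contains no detour by the bound above. If it meets $\mathsf R$, consider its part before the first visit, its part after the last visit, and its excursions from a side path. Each avoids $\mathsf B'$ and could be replaced by a path of weight at least $-CM_1$. So none contains a detour. This proves confinement.

For \eqref{eq:range}, note that $S^L,S^R\ge-CM_1$. A maximizer that avoids $\mathsf R$ has weight at most $CM_1$. A maximizer that meets $\mathsf R$ can be joined at its first visit from the other pinch, at a loss of at most $CM_1$.

\step{Step 5. Thinning.}
Given the core noise, $\cE$ and $T$ are decreasing, and $\cE$ is independent of that noise. By the Harris inequality,
\[
 \varpi_1=\ind_{\cE\cap T}\,\frac{\P(\cE)\,\P(T\mid\text{core})}{\P(\cE\cap T\mid\text{core})}\le1 .
\]
Under the measure $\varpi_1\P$, the core noise has law $\P(\cE)\,\P(\,\cdot\cap T)$, which is a product over the slabs.

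Condition on the core noise in all slabs other than $-3$, and on the noise $\omega^R$ in the enlarged right tube of slab $-3$. Then $T_{-3}$ is an intersection of upper bounds, so $\Psi(y)=\P(\Gamma^L\le y,\ T_{-3}\mid\omega^R)$ is log-concave. By Step~2 there is a fixed set of $\omega^R$, of probability at least $c$, on which $T_{-3}$ and a left path of weight $M_3$ occur together with probability at least $c$. On this set $\Psi(\infty)-\Psi(M_2)\ge c$. By (T3), $\Psi(CM_4)=\Psi(\infty)$. By Lemma~\ref{lem:tools}(d) for the enlarged left tube and the Harris inequality, $\Psi(-M_2)\ge c$. Concavity of $\log\Psi$ gives $\Psi'\ge c_1>0$ almost everywhere on $[-M_2,M_2]$.

Multiply $\varpi_1$ by the indicator of this set of $\omega^R$ and by $\ind\{|\Gamma^L|\le M_2\}c_1/\Psi'(\Gamma^L)$. Call the result $\varpi_2$. It is $\cF(\mathsf c')$-measurable and at most $1$. Under $\varpi_2\P$ the variable $\Gamma^L$ is uniform on $[-M_2,M_2]$. It is independent of $\omega^R$ and of the core noise in the other slabs, whose product law is unchanged.

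\step{Step 6. The law of the weight.}
For $u\in\{a,x\}$, let $V_u^L,V_u^R$ be the best weights from $u$ to the pinches of slab $-4$, among paths that stay in $\mathsf Y^+$ after time $-5$. By Step~4, $\pi_u$ takes the left channel exactly when
\[
 V_u^L+\Gamma^L+S^L>V_u^R+\Gamma^R+S^R,
\]
up to a null event. If both geodesics take the same channel, they meet before reaching $\mathsf c$. Otherwise $z=z^*$ and $w=w^*$. The latter case occurs when $\Gamma^L$ lies in an interval of length
\[
 Q'=(V_x^R-V_a^R)-(V_x^L-V_a^L).
\]
We have $Q'\ge Q$, because $f_x-f_a$ is nondecreasing and the channels begin outside $[-A_0,A_0]$. By \eqref{eq:range} the interval lies in $[-CM_1,CM_1]\subset[-M_2,M_2]$. Its endpoints are independent of $\Gamma^L$, and $Q'$ depends only on slabs $-5$ and $-4$. Integrating over $\Gamma^L$ first,
\[
 \E[\varpi_2\ind\{z\in\mathsf c',\ w\in\cdot\,\}]=c_2\,\P(\cE)\,\E[Q';T_{-5}\cap T_{-4}]\,\tilde\nu_k(\cdot),
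\]
with $c_2$ bounded below. This is a multiple of $\nu_k$, of mass at least $cQ\P(\cE)$. By \eqref{eq:upper}, multiplying $\varpi_2$ by an $\cF(\mathsf c)$-measurable factor in $[0,1]$ gives \eqref{eq:regen}.
\end{proof}

\section{Decoupling and curvature}\label{sec:many}

Let $r$ be large and $K=\lfloor\frac12\log_2r\rfloor$. Call $(a,x,n,\alpha)$ \emph{$r$-admissible} if $|a|,|x|\le r^3$, $x-a\ge r$ and $n\ge r^{10}$. Estimates in this section are uniform over admissible data. Write $W_k=2^k$ and $N_k=N(W_k)$.

\subsection{An adapted path between the geodesics}
Put $D_t(y)=L(x,0;y,t)-L(a,0;y,t)$, which is nondecreasing in $y$, and
\[
 J_t=[D_t(\pi_a(t)),\,D_t(\pi_x(t))].
\]
By metric composition these intervals decrease with $t$, and they contain $H(x)-H(a)-\rho(x-a)$. For $s\in\R$ define the interface $\phi_s(t)=\inf\{y:D_t(y)\ge s\}$, with value $0$ if the set is empty. If $s$ is interior to $J_t$, the interface lies between the geodesics at time $t$. It depends only on rows before $t$.

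For $t\in p\Z$, let $\zeta_\ell(s,t)$ be the variable $\zeta$ of Lemma~\ref{lem:tools}(c) on scale $\ell$, with origin $(\phi_s(t),t)$. For fixed $s$, such variables over disjoint time intervals are independent, and each has the law of $\zeta$. If $s$ is interior to $J_t$ and $\pi_x(t)-\pi_a(t)\le\eta_0\ell$, then
\begin{equation}\label{eq:thin}
 \text{the centered weight of $\pi_a$ during }[t,t+N(\ell)]\text{ is at most }\sqrt\ell\,\zeta_\ell(s,t).
\end{equation}
Since $\E\zeta\le-c$, the geodesics cannot stay close for long without meeting.

\begin{lemma}[Polynomial bounds]\label{lem:poly}
Fix a small $\eps>0$. The following hold with probability at least $1-C/r$.
\begin{enumerate}
\item[(a)] Let $W\in[r^{1/9},r^7]$, and take a time interval in $[0,r^9]$ of length at most $N(W)$. In this interval the position of each geodesic from $[-r^3,r^3]$ changes by at most $r^\eps W$ and stays in $[-r^{10},r^{10}]$. The centered height changes by at most $r^\eps\sqrt W$, along these geodesics and at each fixed position in that range.
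\item[(b)] $N(r^{2/3})\le\tau(a,x)\le r^9/2$.
\item[(c)] Some $s$ in a deterministic set of at most $r^{26}$ points is interior to $J_t$ for all $t\le\tau-N(r^{1/8})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is Lemma~\ref{lem:uniform}(b) with a union bound. It implies the lower bound in (b).

Let $t\le r^9/2$ and suppose $\tau\ge t+N(r^{1/8})$. By (a), on some row between $t$ and $t+N(r^{1/8})$ the geodesic $\pi_a$ covers an interval $I$ of the grid $(v/4)\Z$ which $\pi_x$ avoids. Let $S$ and $S'$ be the best weights from $a$ among paths that cover and avoid $I$, respectively. Joining $\pi_x$ at time $t$ shows that $0\le S-S'\le|J_t|$. For fixed $I$, $S-S'$ is the increment of the row over $I$ plus an independent variable. A union bound over $Cr^{19}$ choices of the row and interval shows that $|J_t|\ge r^{-21}$ for all such $t$, outside an event of probability $C/r$. Also $J_t$ contains a point of $[-r^4,r^4]$, by \eqref{eq:increments}. A grid of mesh $r^{-21}/3$ in $[-2r^4,2r^4]$ thus has a point interior to $J_t$. This proves (c) once we bound $\tau$.

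Take $\ell=r^5$ and $m=\lfloor r\rfloor$, so that $(m+1)N(\ell)\le r^9/2$. Suppose $\tau>(m+1)N(\ell)$. By translation invariance $\E[\pi_x(t)-\pi_a(t)]=x-a$. So with probability $1-C/r$ the gap is at most $\eta_0\ell$ at all times $iN(\ell)$, $1\le i<m$. By the moment bounds on $\zeta$, with probability $1-C/r$ we have $\sum_i\zeta_\ell(s,iN(\ell))\le-cm$ for every grid point $s$. Then \eqref{eq:thin} gives $\pi_a$ centered weight at most $-cr^{7/2}$ over these steps. They last at most $N(2r^6)$, so (a) bounds the same weight below by $-Cr^{3+\eps}$. This is a contradiction.
\end{proof}

\subsection{Most levels are good}

\begin{lemma}\label{lem:good}
For every $\eps>0$ there are $A_0,A,M,\mathcal D$ such that, with probability at least $1-C/r$, the cell containing $z$ is good for all but $\eps K$ levels $k\in[K/2,K]$.
\end{lemma}

\begin{proof}
Work on the event of Lemma~\ref{lem:poly}, with a small exponent $\eps'$. Fix an integer point $z_0$ within distance $1$ of $z$, and a number $s$ as in Lemma~\ref{lem:poly}(c). There are at most $r^{46}$ choices. For each fixed choice we list conditions on the noise that make the cell good. It suffices that each condition fails at more than $\eps K/10$ levels with probability at most $r^{-50}$. Call such failures \emph{rare}. The exponential Chebyshev inequality gives two criteria.
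\begin{itemize}
\item Finitely dependent events of sufficiently small probability are rare.
\item Let $\xi_i$, $K/4\le i\le5K/4$, be finitely dependent with uniformly bounded moments of all orders. Then the events $\max_i2^{-c|i-k|}\xi_i>U$ are rare for large $U$. Indeed, their number is at most $C\sum_i(1+\log(\xi_i/U))\ind\{\xi_i>U\}$, and each exponential moment of a summand tends to $1$ as $U\to\infty$.
\end{itemize}

\step{Step 1. Direction.}
Put the origin at $z_0$. Let $U_kW_k$ be the largest absolute position of the two geodesics during $[-N_k,N_k]$. Then $U_k\le r^{2\eps'}$ for $K/4\le k\le5K/4$. By \eqref{eq:N}, fix $l$ with $7W_{k-l}+20W_{k+l}N_k/N_{k+l}\le W_k$ for all large $k$.

For dyadic $u\in[1,r^{2\eps'}]$, start a flat geodesic at position $6uW_{k-l}$ and time $N_{k-l}$, and run it to time $N_{k+l}$. Choose its slope by Lemma~\ref{lem:uniform}(c), with parameter $20u$ on scale $W_{k+l}$. It stays within $uW_{k-l}$ of its line, except with probability $C_qu^{-q}$. Define three more such geodesics, on the left and for negative times. If all four stay close to their lines and $U_{k\pm l}\le4u$, then ordering of geodesics gives $U_k\le u$.

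Let $\xi_k$ be the largest $u$ for which one of the four fails, or $1$ if none does. These variables are finitely dependent with bounded moments, and
\[
 U_k\le\max\{2\xi_k,\ U_{k-l}/2,\ U_{k+l}/2\}.
\]
Iterate until the index approaches the ends of $[K/4,5K/4]$. For small $\eps'$ the boundary term is at most $1$. So $U_k\le2\max_i2^{-|i-k|/l}\xi_i$ for $K/2\le k\le K+3$. Thus there is $A_0$ such that, except at rare levels, both geodesics stay in $[-A_0,A_0]$ during $[-6,5]$, in the coordinates of the cell. The cell is determined by the row of $z$ and the integer part of its position if we take $\Lambda$ to be an integer.

\step{Step 2. The event $\cE$.}
For large $A$, and then large $M'$, the following fail rarely.
\begin{enumerate}
\item All paths with endpoints in $[-10A,10A]\times[-6,5]$ have weight at most $M'$.
\item Across each of the slabs $-6,-5,-3,3,4$, we have $\cL\ge-M'$ between all points of $[-10A,10A]$.
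\item Each of the regions $\pm[4A,8A]\times[-5,4]$ is crossed from bottom to top by a path of weight at least $-M'$.
\end{enumerate}
Conditions (2) and (3) involve disjoint regions at well-separated levels, and Lemma~\ref{lem:tools}(a) applies. For (1), cut the path at the times at distance $N_i$ from $z_0$, for $K/4\le i\le k+3$. Use \eqref{eq:cone} on scale $W_i$ in the strips between consecutive cuts, with independent variables $\Xi_i$. The linear penalties absorb the growth in position, and the total weight is at most $C_A(1+\sum_i2^{-(k-i)/4}\Xi_i)^{4/3}$. The second criterion applies.

These conditions and Step~1 imply $\cE$ with $M=CM'$. By (2), the passage time from $a$ to any point of $[-10A,10A]$ at time $-5$ is at least the weight of $\pi_a$ up to time $-6$, minus $M'$. Conversely, consider the region between the two paths in (3). From each point of its bottom or sides, (2) and (3) give a path to $\pi_a(5)$ of weight at least $-CM'$. By optimality of $\pi_a$ and (1), the passage time from $a$ to that point exceeds the weight of $\pi_a$ up to time $-6$ by at most $CM'$. Every path from $a$ to $\mathsf B$ passes through such a point, and (1) bounds its remaining part. The same reasoning applies to $x$ and, with time reversed, to the terminal line. Complete paths are bounded by the weight of the geodesic, and paths between points of $\mathsf B$ by (1).

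\step{Step 3. Separation.}
Cut slab $-3$ into steps of scale $\ell=2^{-l'}W_k$. There are at least $2^{l'}$ of them. For large fixed $l'$, the sum of $2^{-l'/2}\zeta_\ell(s,t)$ over these steps is below $-M'$, except at rare levels. By (2) and \eqref{eq:thin}, the gap between the geodesics then exceeds $\eta_02^{-l'}$ at the start of some step. By (1), (2) and Lemma~\ref{lem:tools}(b), except at rare levels neither geodesic moves by a tenth of this amount in the next $\theta'$ units of time, for a small fixed $\theta'$. So $\pi_a$ crosses, and $\pi_x$ avoids, a rectangle from a fixed finite family $\mathcal D$. After increasing $M$, Lemma~\ref{lem:tools}(a) gives $\cL\ge-M$ across every member of $\mathcal D$, again except at rare levels.
\end{proof}

\subsection{The weight forgets the heights}

\begin{proposition}[Decoupling]\label{prop:decouple}
There is $\bar\sigma=\bar\sigma(\rho)\in[\sigma_-,\sigma_+]$ with the following property. Let the data be $r$-admissible, let $|a_1|,\dots,|a_d|\le r^3$, and let $\Theta:\R^d\to\R$ be bounded and Lipschitz in the supremum norm. For every $q$,
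\begin{equation}\label{eq:decouple}
 \bigl|\E\bigl[\Theta(H(a_1),\dots,H(a_d))\,(w(a,x)-\bar\sigma^2)\bigr]\bigr|\le C_q(\log r)^{-q}\|\Theta\|_\infty+Cr^{1/3}\operatorname{Lip}\Theta .
\end{equation}
\end{proposition}

\begin{proof}
Take $q$ to be an integer and apply Lemma~\ref{lem:good} with $\eps=1/(50q)$. Let $\cG_k$ record the level-$k$ cell containing $z$, the noise outside its box, and $B$. If the geodesics do not meet, let it record everything. These $\sigma$-fields increase as $k$ decreases.

\step{Step 1. Coupling.}
Take two $r$-admissible problems, and sample their $\cG_K$-data independently. We reveal more at the levels $k(i)=K-2k_0i-V_i\ge K/2$, where the $V_i$ are independent and uniform on $\{0,\dots,k_0-1\}$.

Suppose the problems have not regenerated before step $i$. Let $p_1,p_2$ be the conditional probabilities that their current cells are good. By Proposition~\ref{prop:regen}, after reducing $\varpi$ by a constant factor, each has a regeneration event of conditional probability $c\min(p_1,p_2)$. This event is determined by the $\cG_{k(i)-k_0}$-data and an auxiliary uniform variable. Given it, $w$ has law $\nu_{k(i)}$. Let the two problems regenerate simultaneously, and in that case complete them with equal values of $w$. Otherwise sample their data at level $k(i+1)$ independently from the residual laws.

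Given the joint past, each problem continues with its correct conditional law. In particular, each environment is independent of $(V_i)$. If $\mathcal U_i$ is the event of no regeneration before step $i$, then
\begin{equation}\label{eq:count}
 \P(\mathcal U_i,\ \text{both cells at step $i$ are good})\le\E[\ind_{\mathcal U_i}\min(p_1,p_2)]=c^{-1}\bigl(\P(\mathcal U_i)-\P(\mathcal U_{i+1})\bigr).
\end{equation}

Divide the steps into $q$ blocks of $m=\lfloor K/(5k_0q)\rfloor$ steps. If an environment has at most $\eps K$ bad levels, the expected number of bad steps is at most $\eps K/k_0\le m/9$. By Hoeffding's inequality and Lemma~\ref{lem:good}, outside an event of probability $Ce^{-cK}$, at least half the steps in each block are good for both problems. Summing \eqref{eq:count} over a block gives
\[
 \P(\mathcal U_{i+m})\le\frac{2}{cm}\,\P(\mathcal U_i)+Ce^{-cK}.
\]
So the two weights differ with probability at most $C_qK^{-q}$. Conditioning on the initial data, the independent variables $\E[w\mid\cG_K]$ of the two problems are within $C_qK^{-q}$ in $L^1$.

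\step{Step 2. The limiting constant.}
It follows that $\E[w\mid\cG_K]$ is within $C_qK^{-q}$ of $\E w$ in $L^1$, and that $\E w$ varies by at most $C_qK^{-q}$ over $r$-admissible data. For $r\le r'\le r^3$ some data are admissible for both $r$ and $r'$. Summing the errors along $r,r^3,r^9,\dots$ gives a constant $\bar\sigma^2$ with
\[
 \E\bigl|\E[w\mid\cG_K]-\bar\sigma^2\bigr|\le C_qK^{-q}.
\]
By Lemma~\ref{lem:poly}(b), $\bar\sigma\in[\sigma_-,\sigma_+]$.

\step{Step 3. The test function.}
Let $t_-<t_+$ be the first and last times of the level-$K$ box around $z$. The centered value of $H(a_i)$ is the maximum, over positions at time $t_-$, of a centered passage time plus a centered height. Restrict the positions to $[-r^{10},r^{10}]$, and replace the height at time $t_-$ by the height at the same position at time $t_+$. The result is $\cG_K$-measurable. On the event of Lemma~\ref{lem:poly} it differs from the true value by at most $Cr^{1/4+\eps'}\le r^{1/3}$, for all $i$ at once. Substituting it into $\Theta$ proves \eqref{eq:decouple}.
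\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\textbf{Step 1. Brownian increments.}
Apply \eqref{eq:stein} with $\sigma=\bar\sigma$ to $h_R(y)=R^{-1/2}(H(Ry)-H(0))$, at $d$ points of $[-A,A]$ with $1\le A\le\log R$. Use Proposition~\ref{prop:decouple} with $r=\sqrt R$. Pairs of starts closer than $r$ occupy a negligible part of the integral. If the second derivatives of $\Phi$ are bounded by $b$ and are $b$-Lipschitz, we get
\begin{equation}\label{eq:clt}
 |\E\Phi(h_R)-\E\Phi(\bar\sigma B)|\le C_q\,d^2Ab\,(\log R)^{-q}.
\end{equation}
This gives \eqref{eq:rate} and convergence of finite-dimensional laws. Tightness follows from \eqref{eq:increments}.

By the monotonicity of passage-time differences, $H(R)-H(0)-\rho R$ is monotone in $\rho$. Its mean is $-\rho R$. So for $|\rho-\rho'|\le1/R$, the increments $H(R)-H(0)$ at the two slopes are within $2$ in $L^1$. By \eqref{eq:increments} they are within $CR^{1/3}$ in $L^2$. Now \eqref{eq:rate} gives
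\begin{equation}\label{eq:sigmacont}
 |\bar\sigma(\rho)-\bar\sigma(\rho')|\le C_q(\log R)^{-q}\qquad\text{for }|\rho-\rho'|\le1/R .
\end{equation}
This proves (ii).

\step{Step 2. A smooth approximation of $j$.}
Work on scale $W$ at slope $\rho$. For $|u|\le1/2$ put
\[
 J(u)=\frac N{\sqrt W}\bigl(j(\rho+u\delta)-j(\rho)+u\delta v\bigr).
\]
By \eqref{eq:compose} at slope $\rho+u\delta$, $J(u)$ is the Ces\`aro limit in $n$ of
\[
 \E\max_y\{\cL(0,0;y,1)-uy+h_W(y)\}.
\]
Here $h_W$ is an independent rescaled height at slope $\rho+u\delta$. Put $A=(\log W)^{1/2}$ and
\[
 \psi(u)=\E\max_{|y|\le A}\{\cL(0,0;y,1)-uy+\bar\sigma(\rho)B(y)\}.
\]
We claim that
\begin{equation}\label{eq:approx}
 |J-\psi|\le C(\log W)^{-8},\qquad|\psi'''|\le C\log W\qquad\text{on }[-\tfrac12,\tfrac12].
\end{equation}
By \eqref{eq:cone}, \eqref{eq:increments} and the moments of $\cL(0,0;0,1)$, restricting to $|y|\le A$ costs $C_qA^{-q}$. Replace $h_W$ by its values at $d$ equally spaced points, and the maximum over these by a soft maximum at inverse temperature $d$. Both changes cost at most $CAd^{-1/3}$, and the same is true for Brownian motion. Take $d=\lceil(\log W)^{30}\rceil$. Then \eqref{eq:clt}, applied conditionally on $\cL$ with large $q$, and \eqref{eq:sigmacont} give the first bound.

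For the second, a change in $u$ is a Cameron--Martin shift of $B$ on $[-A,A]$. So $\psi'''$ is the expectation of the maximum times a random variable of $L^2$ norm at most $CA^{3/2}$. The maximum has bounded second moment, which proves \eqref{eq:approx}.

\step{Step 3. Summation over scales.}
Put $\lambda(\eps)=\eps^{-2}(j(\rho+\eps)+j(\rho-\eps)-2j(\rho))$. For small $\eps$ let $\ell=\log(1/\eps)$, and choose $W$ so that $\delta=\ell^3\eps$. For $\eps'\in[\eps/2,\eps]$, the second difference quotient of $J$ at $0$ with step $\eps'/\delta$ equals $NW^{-3/2}\lambda(\eps')$. By \eqref{eq:approx} it is within $C\ell^{-2}$ of $\psi''(0)$. Also $W^{3/2}/N\le\m(I_\delta)/\delta\le4\lambda(2\delta)$. Hence
\[
 |\lambda(\eps')-\lambda(\eps)|\le C\ell^{-2}\lambda(2\ell^3\eps).
\]
Let $\lambda_k^*$ be the supremum of $\lambda$ over $[2^{-k},\eps_0]$, for a small fixed $\eps_0$. Then $\lambda_{k+1}^*\le(1+Ck^{-2})\lambda_k^*$ for large $k$, so $\lambda$ is bounded. The same inequality now shows that $\lambda(\eps)$ converges as $\eps\to0$, locally uniformly in $\rho$. Its limit is continuous and equals $j''$ as a distribution. Thus $j\in C^2$, and $j''>0$ by \eqref{eq:lowercurv}.

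By \eqref{eq:jbounds}, $-j'$ maps $(\mu_*,\infty)$ onto $(0,\infty)$. Legendre duality gives $g\in C^2(0,\infty)$, with $g''(v)=-1/j''(\rho)<0$ at $v=-j'(\rho)$. This proves (i).
\end{proof}

\end{document}
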